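\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Jb}{\overline{J}}
\newcommand{\Ab}{\overline{A}}
\newcommand{\Ah}{\widehat{A}}
\newcommand{\Fb}{\widetilde{F}}
\newcommand{\sect}[2]{\bigskip\bigskip\noindent\S #1. {\bf #2}\par\nobreak\medskip}
\newenvironment{stmt}[1]{\par\medbreak\noindent{\bf #1.}\enspace\itshape}{\par\medbreak}
\newcommand{\pf}{\par\noindent{\bf Proof}.\par\nobreak}
\newcommand{\step}[1]{\par\medskip\underline{Step #1}.}
\newcommand{\QED}{\par\nobreak\hfill Q.E.D\par\medskip}

\begin{document}
\begin{center}
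Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\large\bf INTEGRABLE SYSTEMS AND}
\medskip
\centerline{\large\bf SINGULAR CALABI-YAU THREEFOLDS}

\sect{0}{Introduction}

We determine how far the Calabi-Yau integrable system extends when the
threefolds become singular. This system, due to Donagi and Markman [DM], is
the family of intermediate Jacobians over the space of pairs $(X,s)$, where
$X$ runs through a complete family of smooth Calabi-Yau threefolds and $s$ is
a holomorphic volume form. Our main result, Theorem 1, allows the special
members of the family to be arbitrary reduced Gorenstein Calabi-Yaus. It says
that the system extends to a {\it proper} Lagrangian fibration with symplectic
singularities if and only if every member has canonical singularities. These
need not be isolated or complete intersections, and the base may be any normal
smoothing component of an obstructed deformation space. There is a
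distinguished extension, which is characterized by local properties and
therefore exists globally. Normal functions extend to it meromorphically
(Theorem 2). In general no extension is a symplectic {\it manifold}
(Theorem 3).

Degenerating intermediate Jacobians have mostly been studied through their
N\'eron models [Z, Cl, GGK, Sn], which are not proper. The compactification
over a curve in [Sai] is usually not Hausdorff. For the Calabi-Yau system, a
local model at a generic point of the discriminant appears in [KSo], and the
behavior near a curve of double points is studied in [DDDHP]. Much more is
known for Lagrangian fibrations by abelian varieties [LSV, Sac, LLX]. The
result closest to ours is Sacc\`a's theorem [Sac]: an {\it algebraic}
Lagrangian fibration has a symplectic compactification, provided that it is
already symplectic over the codimension one points of the base and that its
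form extends to a smooth compactification. Our use of the minimal model
program follows hers. The intermediate Jacobians of Calabi-Yaus, however, have
an indefinite polarization and are in general not algebraic, and the other two
hypotheses have to be proved.

We state Theorem 1 in \S1 and prove there that canonical singularities are
necessary. In \S2 we find an invariant integral class close to
$H^{3,0}\oplus H^{0,3}$, and prove the Torelli-type lemma on which
non-degeneracy rests. A complex transvection along this class turns the
system, locally on the base, into one whose fibers are abelian varieties. We
compactify the new system in \S3. The two systems have a common infinite cyclic
cover, through which we transport the compactification in \S4. The last
section contains the example with no smooth extension, and a question about
non-normal deformation spaces which we leave open.

\sect{1}{Complete families and their models.}

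By a Calabi-Yau threefold we mean a connected, reduced, projective Gorenstein
threefold $X$ with $\omega_X\approx\OO_X$ and $H^1(\OO_X)=0$. A family of them
is a flat, locally projective map $\chi:\X\to\M$ onto a connected normal
complex space. An open subset of a complex space is {\it big} if its
complement is analytic of codimension at least $2$. We call the family
{\it complete} if the Kodaira-Spencer map
$$T_m\M\to{\rm Ext}^1(\Omega^1_{X_m},\OO_{X_m})$$
is injective at all points of some big smooth open subset of $\M$, and is
bijective at one such point where $X_m$ is smooth.

Suppose $X$ has canonical singularities. Then $H^2(\OO_X)=0$, and $X$ has no
vector fields, because it is not uniruled and ${\rm Pic}^0X=0$. Its Kuranishi
space ${\rm Def}(X)$ is therefore a slice to a $PGL$-orbit in a Hilbert scheme,
and is universal at each of its points. This space can be reducible [Gr1].
Every normal irreducible component of it with smooth general member carries a
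complete family. This includes ${\rm Def}(X)$ itself when $X$ is smoothable and
has terminal, or isolated complete intersection, singularities [Na, Gr2].
Similarly, every quintic with canonical singularities lies in a complete
family, namely a slice to its orbit in $|\OO_{\PP^4}(5)|$.

Fix a complete family. Let $B$ be the complement of the zero section in the
line bundle $\chi_*\omega_{\X/\M}$, so that a point of $B$ is a pair $(X,s)$,
and let $n=\dim B$. Let $B^\circ$ be the set of smooth points of $B$ where $X$
is smooth. The Kodaira-Spencer map is bijective at all these points, since its
determinant cannot vanish in codimension $2$ only. On $B^\circ$ we have the
local system $H$ of the groups $H^3(X,\Z)/{\rm torsion}$, with intersection
form $Q$, Hodge bundles $F^p$ and Hodge norm $\|\cdot\|$. The Hermitian form
$h(x):=iQ(x,\overline x)$ equals $\|x\|^2$ on $H^{3,0}$ and $-\|x\|^2$ on
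$H^{2,1}$.

We recall the construction of [DM, \S2]. The map $v\mapsto\nabla_vs$ identifies
$TB^\circ$ with $F^2$, and the relative intermediate Jacobian becomes
$$J=T^*B^\circ/\lambda(H),\qquad\lambda(\xi):=d\,Q(\xi,s).$$
We denote the quotient map by $\exp:T^*B^\circ\to J$. Write the points of
$T^*B^\circ$ as $\lambda(x)$, with $x\in H_\R$. The action form is
$Q(x,\nabla s)$. The function $Q(x,s)$ is holomorphic, being the value of
$\lambda(x)$ on the Euler vector field of $B$. Hence
\begin{equation}\tau:=Q(x,\nabla s)-dQ(x,s)=-Q(dx,s)\label{tau}\end{equation}
descends to a holomorphic $1$-form on $J$. The symplectic form is
$\sigma=d\tau$.

The form $Q$ also defines a closed real $(1,1)$-form $\beta$ on $J$, constant in
the coordinates $x$. We choose its sign so that on each fiber it is a positive
multiple of the Hermitian form dual to $-h|F^2$. It has exactly one negative
direction.

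A {\it model} of $J$ is a connected normal complex space $\Jb$ with a proper map
$\pi:\Jb\to B$ and an identification $\pi^{-1}(B^\circ)=J$ over $B^\circ$. It is
{\it symplectic} if $\sigma$ extends to a non-degenerate form on the smooth
locus and to a holomorphic form on a resolution. The singularities are then
rational and Gorenstein [Be]. A {\it null curve} is a non-constant holomorphic
map from a compact Riemann surface $C$ to a fiber $\Jb_b$ for which
$H^1(\Jb_b,\Z)\to H^1(C,\Z)$ is zero. Rational curves in fibers are null, and a
torus contains no null curves.

\begin{stmt}{Theorem 1}
For a complete family of Calabi-Yau threefolds, the following are equivalent:
\begin{itemize}
\item[{\rm(i)}] Every member of the family has canonical singularities.
\item[{\rm(ii)}] $J$ has a symplectic model.
\item[{\rm(iii)}] $J$ has a smooth model on which $\sigma$ is holomorphic.
\end{itemize}
When they hold, there is a unique symplectic model $\pi:\Jb\to B$ which has the
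following two properties locally over $B$:
\begin{itemize}
\item[{\rm(a)}] For some big smooth open set $B^1\supset B^\circ$, the map
$\exp$ extends to a local isomorphism of $T^*B^1$ onto a big open subset
$N\subset\Jb$.
\item[{\rm(b)}] The class of $\beta$ extends to a class $\theta\in H^2(\Jb,\R)$
which vanishes on the zero section over $B^1$ and has positive degree on every
null curve.
\end{itemize}
All fibers of $\pi$ are Lagrangian, of pure dimension $n$. In particular $\pi$ is
flat over the smooth locus of $B$.
\end{stmt}

Property (b) takes the place of ampleness of the theta divisor. For an elliptic
surface with a section, the analogues of (a) and (b) describe the minimal
Weierstrass model.

Clearly (ii) implies (iii). We prove now that (iii) implies (i), and the rest
of the theorem in \S4. The link between bounded volume and canonical
singularities is familiar from [W].

\medskip\noindent{\bf Proof that (iii) implies (i)}.\par\nobreak
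Let $Z$ be a model as in (iii), and let $b_0=(X,s)\in B$. Choose a real
analytic arc $b:[0,1]\to B$ with $b(0)=b_0$ and $b(t)\in B^\circ$ for $t>0$. The
set $[0,1]\times_BZ$ is compact and semianalytic. By Hardt's theorem
[vdD, Ch.~9] it has, over some interval $(0,\varepsilon]$, a trivialization with
subanalytic graph. This carries a linear circle in $J_{b(\varepsilon)}$, of
primitive class $\xi\in H$, to loops $\Gamma_t\subset J_{b(t)}$. The loops sweep
out a relatively compact subanalytic surface, which has finite area. By
(\ref{tau}), $\int_{\Gamma_t}\tau=-Q(\xi,s)$. Since $\sigma$ is bounded, Stokes'
theorem shows that all periods of $s$ are bounded along the arc. So is
$h(s)=i\int s\wedge\overline s$.

By Fatou's lemma, $s$ is square integrable on the smooth locus of $X$. It
therefore extends holomorphically to a resolution $p:X'\to X$, so that
$p_*\omega_{X'}=\omega_X$. As $p_*\omega_{X'}$ is contained in $\omega_X$ times
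the conductor ideal, $X$ is normal, and its singularities are canonical.
\QED

\sect{2}{Periods near a canonical threefold.}

From now on we assume (i). We fix $b_0=(X,s)\in B$ and work with germs over
$b_0$. Thus we shrink $B$ without notice to Stein neighborhoods of $b_0$, and
irreducibility refers to germs. If the pullback of $H$ to the complement of a
smooth divisor has unipotent monodromy, we write $\Fb^p$ for the Hodge
subbundles of Deligne's canonical extension.

We use the following consequences of Schmid's norm estimates [Sc, Theorem 6.6]
on a punctured disc. A single-valued flat section has bounded Hodge norm. In
the unipotent case, a section of the canonical extension has norm
$O(|\log|t||^k)$ for some $k$.

\begin{stmt}{Lemma 1}
There are a primitive flat section $\gamma$ of $H$ on $B^\circ$ and a constant
$\mu>0$ such that
$$\|\gamma^{0,3}\|\geq\mu,\qquad\|\gamma^{0,3}\|\geq2\|\gamma^{1,2}\|.$$
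The norms $\|\gamma\|$ and $\|s\|$ are bounded, and $a:=Q(\gamma,s)$ extends to a
nowhere vanishing holomorphic function on $B$.
\end{stmt}

\pf
A class $x\in H^3(X,\C)$ extends to a neighborhood of $X$, and so gives a flat
section on $B^\circ$. Let $x^p$ be its component of type $(p,3-p)$. Along a
curve with coordinate $z$, write $\nabla=D+\vartheta\,dz+\vartheta^*d\overline z$,
where $D$ is the metric connection and $\vartheta$ the Higgs field. Then
$D_zx^p=-\vartheta x^{p+1}$, $D_{\overline z}x^p=-\vartheta^*x^{p-1}$ and
$D_{\overline z}\vartheta=0$, whence
$$\partial_z\partial_{\overline z}\|x^p\|^2=\|\vartheta x^{p+1}\|^2
+\|\vartheta^*x^{p-1}\|^2+\|\vartheta x^p\|^2+\|\vartheta^*x^p\|^2\geq0.$$

Let $b'$ be a point over $b_0$ in a resolution of $B$. In a chart, take a closed
linear disc $\Delta_r$ of radius $r$ and center $b'$ with
$\Delta_r\setminus\{b'\}\subset B^\circ$. A small translate of $\Delta_r$ has its
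boundary in $B^\circ$. It leaves $B^\circ$ at finitely many points only, and near
these $\|x^p\|$ is bounded on it. The maximum principle gives
\begin{equation}\limsup_{b\to b'}\|x^p\|\leq\max_{\partial\Delta_r}\|x^p\|.
\label{max}\end{equation}
In particular, $\|x\|$ is bounded near $b_0$.

Let $X'\to X$ be a resolution. Since $X$ has rational singularities, the map
$H^3(X,\C)\to H^3(\OO_X)=H^3(\OO_{X'})$ is onto [Ko]. So the image of $H^3(X)$ in
$H^3(X')$ is a Hodge substructure containing $H^{0,3}$, hence also $H^{3,0}$. By
strictness, some $e\in F^3H^3(X,\C)$ maps to a generator of $H^{3,0}(X')$. We
scale it so that $h(e)=1$.

Specialization to the limit mixed Hodge structure along $\Delta_r$ respects
Hodge filtrations. So after a base change making the monodromy unipotent, $e$
agrees at $t=0$ with a section of $\Fb^3$. The difference has norm
$O(|t|\,|\log|t||^k)$. Thus for $x=e$ and $p<3$, the right side of (\ref{max})
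tends to $0$ with $r$. We conclude that as $b\to b_0$ in $B^\circ$, we have
$\|e^p\|\to0$ for $p<3$, and therefore $\|e^3\|\to1$.

A class in $H^3(X,\Q)$ close enough to $e+\overline e$ now has, near $b_0$, a
$(0,3)$-part of norm at least $3/4$ and a $(1,2)$-part of norm at most $1/4$. Let
$\gamma$ be its primitive multiple in $H$. The function $a$ is obtained by
pairing $s$ with the image of $\gamma$ in $R^3\chi_*\OO$ under relative duality,
so it is holomorphic on $B$. From $|a|=\|\gamma^{0,3}\|\,\|s\|$ we see that $\|s\|$
is bounded. Integration near a smooth point of $X$ bounds $\|s\|$ from below, so
$a(b_0)\neq0$.
\QED

The next lemma is where we use completeness at the singular members. Its proof
rests on Schlessinger's observation [Sl] that deformations extend across subsets
of depth $3$.

\begin{stmt}{Lemma 2}
Let $\phi:\Delta\to B$ be a holomorphic disc with $\phi(\Delta^*)\subset B^\circ$
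and unipotent monodromy. Assume that $\phi(0)$ lies over a smooth point of $\M$
where the Kodaira-Spencer map is injective. Then the isomorphism
$\phi^*T^*B\approx(F^2)^*$ on $\Delta^*$ extends to a holomorphic map
$\phi^*T^*B\to(\Fb^2)^*$.
\end{stmt}

\pf
Let $\eta$ be a section of $\Fb^2$, and let $v$ be the vector field along
$\phi|\Delta^*$ with $\nabla_vs=\eta$. We must show that $v$ is holomorphic at $0$.

Let $\X_\Delta\to\Delta$ be the induced family, with central fiber $X_0$, and let
$j:U\hookrightarrow\X_\Delta$ be the complement of ${\rm Sing}\,X_0$. Choose a
projective resolution $\Y\to\X_\Delta$ which is an isomorphism over $U$ and whose
central fiber $Y_0$ has normal crossing support. By Steenbrink [St1, \S2],
[St2, 2.11], the relative logarithmic de Rham cohomology of $\Y$ is the
canonical extension, and its Hodge graded pieces are the locally free direct
images of the $\Omega^p_{\Y/\Delta}(\log Y_0)$. So $\eta$ gives a class in
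$H^1(\Y,\Omega^2_{\Y/\Delta}(\log Y_0))$. Restricting to $U$ and dividing by $s$,
we get
$$\kappa\in H^1(U,T_{U/\Delta}).$$
For $t\neq0$, $\kappa(t)$ is the Kodaira-Spencer class of $v(t)$.

The class $\kappa$ defines a deformation $U_\epsilon$ of $U$ over
$\Delta_\epsilon:=\Delta\times{\rm Spec}\,\C[\epsilon]/(\epsilon^2)$. Now $\X_\Delta$
is Cohen-Macaulay of dimension $4$, and ${\rm Sing}\,X_0$ has dimension at most
$1$. Hence $j_*\OO_U=\OO_{\X_\Delta}$ and $R^1j_*\OO_U=0$ [BS, Ch.~II], and
$$0\to\OO_{\X_\Delta}\stackrel{\epsilon}{\to}j_*\OO_{U_\epsilon}\to\OO_{\X_\Delta}\to0$$
is exact. Lifting local embedding coordinates exhibits $j_*\OO_{U_\epsilon}$ as the
structure sheaf of a complex space. This space is proper and flat over
$\Delta_\epsilon$, and it extends $\X_\Delta$.

Its classifying map $\Delta_\epsilon\to{\rm Def}(X_0)$ is a holomorphic vector field
$w$ along the arc $\Delta\to{\rm Def}(X_0)$. For $t\neq0$, $w(t)$ is the image of
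$v(t)$, since the two have the same Kodaira-Spencer class. By hypothesis
$\M\to{\rm Def}(X_0)$ is an immersion, so the projection of $v$ to $T\M$ is
holomorphic at $0$. The remaining component of $v$ is determined by $v(a)$,
because the Euler field takes $a$ to $a\neq0$. And $v(a)=Q(\gamma,\eta)$ is
holomorphic, as $\gamma$ is a section of the canonical extension.
\QED

\sect{3}{The abelian system.}

Fix a real number $c>2/\mu^2$, and consider the flat automorphism
$$g(x):=x+ic\,Q(\gamma,x)\,\gamma$$
of $H_\C$. It preserves $Q$. For $x=x_0+x_1\in H^{3,0}\oplus H^{2,1}$ we compute
$$h(gx)=\|x_0\|^2-\|x_1\|^2-2c\,|Q(\gamma,x)|^2.$$
This is negative whenever $x\neq0$. Indeed, if $\|x_1\|\leq\|x_0\|$ then Lemma 1
gives $|Q(\gamma,x)|\geq\mu\|x_0\|/2$. So the bundle $gF^2$ satisfies both of
Riemann's bilinear relations. Put $s':=gs$ and $\ell(\xi):=Q(\xi,\gamma)$. Then
\begin{equation}
A:=T^*B^\circ/\lambda'(H),\qquad
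\lambda'(\xi):=d\,Q(\xi,s')=\lambda(\xi)+ic\,\ell(\xi)\,da\label{twist}
\end{equation}
is a family of principally polarized abelian varieties. (In the language of
[DM, \S1], we have added a constant to the period matrix and kept the cubic.)

Write the points of $T^*B^\circ$ as $\lambda'(x')$. The computation (\ref{tau}) gives
$\tau=-Q(dx',s')$, so $\tau$ and $\sigma$ descend to $A$. The analogue $\beta'$ of
$\beta$ is now semipositive. Both $\tau$ and $\beta'$ annihilate the tangent spaces
to the leaves $x'={\rm const}$. On a fiber, the square of the $\beta'$-length of
$\tau$ is a fixed multiple of $|h(s')|\leq\|s\|^2+2c|a|^2$, which is bounded. Thus
\begin{equation}i\,\tau\wedge\overline\tau\leq C\beta'\label{dom}\end{equation}
for some constant $C$. Models of $A$ are defined in the same way as models of $J$.

\begin{stmt}{Lemma 3}
$A$ has a symplectic model $\pi:\Ab\to B$ which is projective over $B$ and
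satisfies {\rm(a)}. It carries a relatively ample line bundle whose Chern class is
a positive multiple of $[\beta']$ on $A$ and vanishes on the zero section over
$B^1$. Its fibers are Lagrangian, of pure dimension $n$.
\end{stmt}

\pf
\step{I} We start with any smooth projective model. Let $\G\to\A$ be the universal
principally polarized abelian variety of dimension $n$ with level $3$ structure,
and let $\overline\G$ be a projective compactification which is equivariant for
$\Gamma=Sp_{2n}(\Z/3)$. The level structures on $A$ form a $\Gamma$-cover of
$B^\circ$, which extends to a finite cover $B_1\to B$. By Borel's extension theorem
[Bo], the classifying map from $B_1$ to any projective compactification of $\A$ is
meromorphic. So the closure of $A\times_BB_1$ in $B_1\times\overline\G$ is analytic.
Dividing by $\Gamma$ and resolving, we get a smooth model $Z$ of $A$, projective
over $B$. The zero section $o$ and the multiplications $[k]$ are meromorphic on it.

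A smooth toroidal compactification of $\A$ carries a semi-abelian scheme extending
$\G$, whose Lie algebra is dual to the canonical extension of the Hodge bundle
[FC, Ch.~IV, VI]. Using its exponential map, and the flatness of $g$, we obtain:

\begin{itemize}
\item[$(*)$] Let $S\to B$ be a map from a manifold, taking the complement of a
smooth divisor into $B^\circ$, with monodromy trivial modulo $3$ (hence unipotent).
Then the image in $A$ of any holomorphic section of $(\Fb^2)^*$ on $S$ is a
meromorphic map from $S$ to $Z$.
\end{itemize}

\step{II} We show that $\tau$ is holomorphic on $Z$. A square integrable holomorphic
function extends across an analytic set. So by (\ref{dom}) it suffices to show that
$\beta'$ has locally finite mass on $Z$.

Let $L$ be the restriction of the Poincar\'e bundle to the diagonal. It is
relatively ample, and it has a canonical metric with curvature form $2\beta'$, for
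which the isomorphism $[2]^*L\approx L^4$ is an isometry. The bundle and the
isomorphism are algebraic on $\G$. So a power of $L$ extends to a bundle
$\OO(\Theta)$ on $Z$, for which the isomorphism is meromorphic.

Let $\varphi$ be the logarithm of the ratio of the canonical metric to a smooth
metric on $\OO(\Theta)$. Let $f\not\equiv0$ be a holomorphic function on $B$, with
$|f|<1/2$, which vanishes outside $B^\circ$. Then $\varphi\circ[2]-4\varphi$ is, up to
sign, the logarithm of the norm of our meromorphic isomorphism in the smooth
metrics, so it is $O(|\log|f||)$. Taking suprema over a fiber, as in Tate's
construction of heights, we find
$$3\sup|\varphi|\leq\sup|\varphi\circ[2]-4\varphi|=O(|\log|f||).$$
Hence locally on $Z$ we have $\beta'=dd^cu$ with $u\leq-C'\log|f|$. The function
$u+C'\log|f|$ is plurisubharmonic and bounded above off $\{f=0\}$, so it extends
plurisubharmonically. This gives the finite mass.

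\step{III} Let $D$ be a prime divisor of $B$ in the complement of $B^\circ$. Near a
general point of $D$, the cover $B_1$ is smooth. Apply Lemma 2 to the discs in $B_1$
transverse to the preimage of $D$. It shows that the tautological section on
$S=T^*B\times_BB_1$ is a holomorphic section of $(\Fb^2)^*$. By $(*)$, the map
$\exp:T^*B\dashrightarrow Z$ is meromorphic there.

This map is then holomorphic at the general point of the divisor $T^*B|_D$. It pulls
$\sigma$ back to the standard form, so it is a local isomorphism at that point. Hence
it takes $T^*B|_D$ to a prime divisor $E_D\subset Z$ which dominates $D$, and along
which $\sigma^n$ does not vanish. Let $P$ be the sum of all the prime divisors in
$Z\setminus A$ other than the $E_D$. Then $K_Z={\rm div}(\sigma^n)$ is effective and
supported on $P$.

\step{IV} We contract $P$. Since $B$ is Stein, we may take $\Theta$ effective. We claim
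that there is an integer $r$ with the following property: if $\psi$ is a meromorphic
function and ${\rm div}\,\psi+m\Theta$ is effective away from $P$, with $m\geq0$, then
${\rm div}\,\psi+m(\Theta+rP)\geq0$. This is a form of the negativity of degenerate
divisors, cf.\ [Nk, III.5].

If the claim fails, there are effective divisors
$G_j={\rm div}\,\psi_j+m_j\Theta+R_j$, where $R_j\neq0$ is effective, is supported on
$P$, has no component in common with $G_j$, and satisfies $m_j/|R_j|\to0$. Here
$|R_j|$ is the sum of the coefficients. Passing to a subsequence, we may assume that
$R_j/|R_j|\to R\neq0$ and that no $G_j$ contains a component of $R$. Let $d$ be the
dimension of the image of $R$ in $B$. Near a general point of this image, cut $Z$ by
$d$ very general hypersurfaces from $B$, and then by very general relatively very ample
divisors. We get a smooth surface on which $R$ is a non-zero compact curve having no
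component in any $G_j$. If $d\leq n-2$, this curve is contracted by a generically
finite map. If $d=n-1$, it lies in a connected fiber of a map to a disc, and omits
the components coming from $E_D$. In both cases $R^2<0$. But
$0\leq(G_j\cdot R)/|R_j|\to R^2$, which proves the claim.

For small rational $\varepsilon>0$ the pair $(Z,\varepsilon(\Theta+(r+1)P))$ is klt. Its
log canonical divisor is $\varepsilon(\Theta+R_0)$, where $R_0\geq(r+1)P$ is supported on
$P$. The relative log canonical algebra of a klt pair which is projective over a
complex space is locally finitely generated [Fu, Theorem 1.18]. Let $\Ab$ be its Proj.
It is normal and projective over $B$, and it equals $A$ over $B^\circ$. As for any log
canonical model, $\Ab\dashrightarrow Z$ contracts no divisor, $Z\dashrightarrow\Ab$
contracts every divisor in the stable base locus, and the transform of $\Theta+R_0$ is
$\Q$-Cartier and relatively ample. By the claim, $P$ is contracted. The $E_D$ are not,
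since the preimage of $D$ in $\Ab$ must contain a divisor dominating $D$.

So $\Theta$ becomes relatively ample on $\Ab$, and $\sigma^n$ has no zeros on the smooth
locus. Also $\tau$ and $\sigma$ are holomorphic on any resolution, because they are
holomorphic on $Z$. Thus $\Ab$ is a symplectic model.

\step{V} We verify (a). By normality, Hamiltonian vector fields extend across the
singular locus of $\Ab$. Those coming from functions on $B$ are tangent to the compact
fibers. So over the smooth locus of $B$, the translation action of $T^*B$ extends to
$\Ab$, and $\exp$ is equivariant.

It follows that if $\exp$ extends as a local isomorphism near one point of $T_b^*B$,
it does so near all of them. This happens exactly when $o$ is holomorphic at $b$ and
$o(b)$ is a smooth point of $\Ab$. These $b$ form a Zariski open set $B^1$, which is big
by Step III.

Over a general point of $D$, the preimage of $D$ is the irreducible divisor $E_D$. Its
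general fiber over $D$ is irreducible, because $o$ gives a section through its smooth
locus. So after shrinking $B^1$ we may assume that all fibers over $B^1$ are
irreducible. In such a fiber, the locus where $\pi$ is a submersion is connected and
all orbits in it are open, so it is a single orbit. Hence the image $N$ of $\exp$ is
the whole submersive locus of $\pi$ over $B^1$. Its complement is analytic and contains
no divisor.

The class $o^*c_1(\Theta)\in H^2(B^1,\Z)$ vanishes on $B^\circ$, so it is of the form
$\sum d_D[D]$. We replace $\Theta$ by $\Theta-\sum d_DE_D$ and repeat Steps IV and V.
This changes $\Ab$ and $B^1$ only in codimension at least $2$, and makes
$o^*c_1(\Theta)=0$.

\step{VI} Finally we treat the fibers, following the ideas of Matsushita and Kaledin
[Ma, Ka]; see also [dCKS, \S7]. By [KSc, Theorem 1.11], forms on the smooth locus have
functorial pullbacks under all maps between spaces with rational singularities. These
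pullbacks commute with $d$, since they can be computed on a resolution. It is in this
sense that we restrict $\tau$ and $\sigma$ to submanifolds of $\Ab$.

Let $W$ be a component of a fiber. Stratify $\Ab$ by its iterated singular loci, and let
$Y$ be the stratum containing the general point of $W$. The Hamiltonian flow $\Psi_z$ of
any local holomorphic function $u$ preserves $Y$. Restricting the identity
$\Psi^*\sigma=\sigma\pm dz\wedge du$ to $\Delta\times Y$, we see that $du|_Y$ lies in the
image of $\sigma|_Y$. So $\sigma|_Y$ is non-degenerate. On the other hand, the pullback
of $\tau$ to a projective resolution of $W$ is closed, so $\sigma|_W=0$. Therefore
$n\leq\dim W\leq\frac12\dim Y\leq n$.
\QED

\sect{4}{The extended Calabi-Yau system.}

We need a standard fact about rational singularities.

\begin{stmt}{Lemma 4}
Let $V$ have rational singularities, let $N\subset V$ be a big smooth open subset, and
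let $p:W\to V$ be a resolution which is an isomorphism over $N$. Then $R^1p_*\Z=0$, and
$H^1(V,\Z)\to H^1(N,\Z)$ is bijective.
\end{stmt}

\pf
The exponential sequence embeds $R^1p_*\Z$ in $R^1p_*\OO=0$. Hence
$H^1(V,\Z)=H^1(W,\Z)$, and this group injects into $H^1(N,\Z)$. The residues of a class
in $H^1(N,\Z)$ form an exceptional divisor on $W$ whose cohomology class is zero. By the
negativity lemma [KM, 3.39] this divisor vanishes, so the class extends to $W$.
\QED

Here and below we apply the negativity lemma to proper bimeromorphic maps. Locally on
the target these are dominated by projective ones, by Hironaka's Chow lemma. For the
same reason their fibers are connected by chains of curves.

\medskip\noindent{\bf End of the proof of Theorem 1}.\par\nobreak
We construct $\Jb$ near $b_0$ and prove that it is unique. The local models then glue.

\step{I} Since $\gamma$ is primitive, $\ell:H\to\Z$ is onto. By (\ref{twist}), $\lambda$
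and $\lambda'$ agree on $\ker\ell$. So
$$\Ah^\circ:=T^*B^\circ/\lambda(\ker\ell)$$
is an infinite cyclic cover of both $J$ and $A$. The two deck groups are generated by
the translations $T$ and $T'$ through $\lambda(\xi)$ and $\lambda'(\xi)$, where
$\ell(\xi)=1$. If $\Phi_z$ denotes translation by $z\,da$, which is the Hamiltonian flow
of $a$, then
\begin{equation}T=T'\circ\Phi_{-ic}.\label{deck}\end{equation}

The cover $\Ah^\circ\to A$ becomes trivial when pulled back by $\exp$. By (a) it extends
over $N$, and by Lemma 4 it extends to an unramified cover $\Ah\to\Ab$. The flow $\Phi$
extends to $\Ab$, because $a$ is holomorphic on $B$. It lifts to a flow on $\Ah$ commuting
with $T'$. So (\ref{deck}) defines an automorphism $T$ of $\Ah$ over $B$, and we put
$$\Jb:=\Ah/\langle T\rangle.$$

\step{II} We must show that $T$ acts freely and properly, and that the quotient is proper
over $B$. Choose a continuous function $\rho:\Ah\to\R$ with $\rho\circ T'=\rho+1$. Then
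$(\pi,\rho):\Ah\to B\times\R$ is proper, and the functions
$$\rho_m:=\rho\circ T^m-\rho=m+\rho\circ\Phi_{-imc}-\rho$$
descend to $\Ab$. It is enough to find one $m$ for which $\rho_m$ has no zero on the fiber
over $b_0$. For then, after shrinking $B$, the map $T^m$ moves $\rho$ always in the same
direction, by an amount which is bounded and bounded away from $0$.

We claim that for every $b\in B$ there is a number $\kappa(b)$ with
$\rho_m=m\kappa(b)+O(1)$ on $\Ab_b$. Let $W$ be a projective resolution of a component of
$\Ab_b$ to which the flow lifts, and let $v$ be the vector field of the flow. The map
$\rho:W\to\R/\Z$ is homotopic to a harmonic one. So on the induced cover of $W$ we have
$\rho={\rm Re}\int\alpha+O(1)$, for some holomorphic $1$-form $\alpha$ on $W$. The function
$\alpha(v)$ is constant, and therefore
$$\rho\circ\Phi_z-\rho={\rm Re}(z\,\alpha(v))+O(1).$$
This proves the claim on each component. The numbers obtained agree, because $\Ab_b$ is
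connected.

The function $\kappa$ is continuous. Indeed, by the relation
$\rho_{km}=\sum_{j<k}\rho_m\circ T^{jm}$, the number $m\kappa(b)$ lies between the extreme
values of $\rho_m$ on $\Ab_b$. And if $\rho_m/m$ is close to a constant on one fiber, it is
so on the nearby fibers.

For $b\in B^\circ$ we can compute $\kappa(b)$. Define real linear functions on $T_b^*B$ by
$l(\lambda(x))=\ell(x)$ and $l'(\lambda'(x))=\ell(x)$. They have the same kernel, and
$\rho-l'$ is bounded on $\Ah_b$. So for $\ell(\xi)=1$ we have $\kappa(b)=l'(\lambda(\xi))$,
and
$$1/\kappa(b)=l(\lambda'(\xi))=1+c\,\ell(y),\qquad\mbox{where }\lambda(y)=i\,da=i\lambda(\gamma).$$
The Hodge components of $y$ are $\pm i$ times those of $\gamma$, so
$|\ell(y)|\leq\|\gamma\|^2$. By Lemma 1, $|\kappa|$ is bounded away from $0$ on $B^\circ$.
Hence $\kappa(b_0)\neq0$, and any large $m$ will do.

\step{III} Thus $\Jb$ is a model of $J$. It is locally isomorphic to $\Ab$, compatibly with
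$\pi$ and $\sigma$. So it is symplectic and its fibers are Lagrangian of dimension $n$. It
is Cohen-Macaulay, hence flat over the smooth locus of $B$.

The map $\exp:T^*B^1\to\Ab$ lifts to $\Ah$, and the image of the lift is invariant under
$\Phi$. By (\ref{deck}), its translates under $T$ are the same as its translates under $T'$.
They therefore fill a big open subset of $\Ah$, which gives (a).

For (b), choose a continuous $u:\Ah\to\R$ with $u\circ T=u+1$. The self-map
$x\mapsto\Phi_{icu(x)}(x)$ of $\Ah$ is homotopic to the identity and intertwines $T$ with
$T'$. It descends to a continuous map $q:\Jb\to\Ab$. Let $\theta$ be a positive multiple of
$q^*c_1(\Theta)$. Over $B^\circ$ we can deform $u$ linearly to $l$. This deforms $q$ to the
map $\lambda(x)\mapsto\lambda'(x)$, which pulls $\beta'$ back to $\beta$. So for the right
multiple, $\theta$ extends $[\beta]$. The zero section over $B^1$ lifts to $\Ah$, so $\theta$
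vanishes on it by Lemma 3. A null curve also lifts to $\Ah$. Its $\theta$-degree is then a
positive multiple of the $\Theta$-degree of the holomorphic image of this lift in $\Ab$,
which is positive.

\step{IV} Before proving uniqueness we note a criterion for a map to $\Jb$ to be
meromorphic.

\begin{itemize}
\item[$(**)$] Let $S$ be a normal space over $B$, and let $\widehat\nu$ be a holomorphic map
over $B$ from a dense Zariski open subset of $S$ to $\Ah$. If its projection to $\Ab$ is
meromorphic on a big open subset of $S$, then its projection to $\Jb$ is meromorphic on $S$.
\end{itemize}

Indeed, $\Ab$ is projective over $B$, so the map to $\Ab$ is meromorphic on $S$ by Levi's
theorem. It becomes holomorphic on a smooth modification of $S$. The pullback of the cover
$\Ah$ to this modification has a section over a dense Zariski open set, and hence
everywhere.

\step{V} Let $\Jb_1$ be any symplectic model satisfying (a) and (b) near $b_0$, and let
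$\Jb_2$ be the one just constructed. We may use the same $B^1$ for both. The local maps
$\exp_2\circ\exp_1^{-1}$ agree with the identity on $J$. So they glue, and identify the two
big open sets $N$. By Lemma 4, the restriction of the cover $\Ah\to\Jb_2$ to $N$ extends to
$\Jb_1$. Applying $(**)$ to simply connected open subsets of $\Jb_1$, we see that
$\Jb_1\dashrightarrow\Jb_2$ is bimeromorphic. Let $p_i:W\to\Jb_i$ be a common resolution which
is an isomorphism over $N$.

On $N$, the class $\theta_1-\theta_2$ is a combination of the classes of the divisors in
$N\setminus J$. By (a) these are pullbacks of divisors in $B^1$. Since the class vanishes on
the zero section, it vanishes on $N$. So $p_1^*\theta_1-p_2^*\theta_2$ is the class of a real
divisor $G$ which is exceptional for both $p_1$ and $p_2$.

Let $C\subset W_b$ be a curve contracted by $p_1$. By Lemma 4 and proper base change,
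$H^1(W_b,\Z)$ comes from $\Jb_{1,b}$, so it restricts to zero on $C$. Hence $p_2$ takes $C$ to
a point or to a null curve. Thus $G\cdot C\leq0$, with equality only if $p_2$ contracts $C$.
The negativity lemma gives $G\geq0$, and by symmetry $G\leq0$. So $G=0$, and $p_1$ and $p_2$
contract the same curves. They therefore have the same fibers, and $\Jb_1=\Jb_2$.
\QED

Donagi and Markman showed that $\tau$ vanishes on every normal function [DM, Theorem 4 and
the remarks after it]. We can now follow normal functions across the singular threefolds.
We consider those which are admissible in the sense of [Sai], a class which includes the
Abel-Jacobi images of algebraic families of cycles. The only property we use is the
following [Sai, Sn]: near a general point of a boundary divisor, after a base change making
the monodromy unipotent, some non-zero multiple of an admissible normal function lifts to a
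holomorphic section of $(\Fb^2)^*$.

\begin{stmt}{Theorem 2}
Let $\Jb\to B$ be the distinguished model of Theorem 1. Let $S\to B$ be a holomorphic map from
a connected manifold, and let $\nu:S^\circ\to J$ be a normal function on a dense Zariski open
subset, admissible relative to $S$. Then $\nu$ is a meromorphic map from $S$ to $\Jb$. If
$S\to B$ is proper, the closure of $\nu(S^\circ)$ is an isotropic analytic subvariety of $\Jb$.
It is Lagrangian if $S\to B$ is also surjective.
\end{stmt}

\pf
The first assertion is local on $S$, so we may use the cover $\Ah$. Near a general point of a
divisor in $S\setminus S^\circ$, make a base change after which the monodromy is trivial modulo
$3$, and let $\eta$ be a holomorphic section of $(\Fb^2)^*$ lifting $k\nu$. The class of the
cover $\Ah^\circ\to J$ pulls back to zero under $k\nu$, and hence under $\nu$. So its pullback to
$S^\circ$ has no residues. On a ball in $S$, $\nu$ therefore has a lift $\widehat\nu$ to
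$\Ah^\circ$.

Let $\nu'$ be the projection of $\widehat\nu$ to $A$. Near the same general point,
$k\widehat\nu$ differs from the image of $\eta$ by some $T^j$. So $k\nu'$ is the image of
$\eta-ijc\,da$. This is again a holomorphic section of $(\Fb^2)^*$, because
$da=Q(\gamma,\cdot)$. By $(*)$, $k\nu'$ is meromorphic there. So is $\nu'$, as $[k]$ is
meromorphic on $\Ab$ and finite on $A$. Now $(**)$ shows that $\nu$ is meromorphic. The other
assertions follow from Remmert's proper mapping theorem and the equation $\nu^*\tau=0$.
\QED

\sect{5}{Singularities of the total space.}

One would like the extended system to be a symplectic manifold. This can fail even for a
nodal threefold, and even if we give up (a) and (b). Let $M(x)$ be a general symmetric
$8\times8$ matrix of linear forms on $\PP^3$, and let $X$ be the double solid
$$y^2=\det M(x).$$
It is a Calabi-Yau threefold with $k=84$ nodes, lying over the points where $M$ has corank
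$2$. Its Kuranishi family is complete, with smooth base.

\begin{stmt}{Theorem 3}
For the Kuranishi family of this $X$, the system $J$ has no smooth symplectic model over any
neighborhood of $b_0=(X,s)$.
\end{stmt}

The $2$-torsion which causes this is known from [Ad, KKSS]. The last step of the proof is
modelled on the smoothness criterion for hypertoric varieties [BD].

\medskip
\pf
\step{I} Let $\delta_1,\dots,\delta_k\in H$ be the vanishing cycles, and let
$a_j:=Q(\delta_j,s)$. Up to a unit, $a_j$ is the smoothing parameter of the $j$-th node. The
ideal $I$ of the $84$ points in $\PP^3$ has a resolution [Jo]
$$0\to\OO(-9)^{28}\to\OO(-8)^{63}\to\OO(-7)^{36}\to I\to0,$$
so $H^1(I(8))=0$ and the nodes can be smoothed independently. Thus the $a_j$ are part of a
coordinate system at $b_0$, the $\delta_j$ are independent, and
$B^\circ=\{a_1\cdots a_k\neq0\}$.

Each $\delta_j$ is primitive. Indeed, the discriminant of octic surfaces is irreducible, so
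all vanishing cycles are conjugate up to sign. Near an octic with an $A_2$-point, two of them
have intersection number $\pm1$.

We claim that $\sum\delta_j$ is divisible by $2$. Over the cone on the smooth locus $X^0$, the
matrices $m$ with $m^tm=M(x)$ and $\det m=y$ form a principal $SO_8(\C)$-bundle. Now $X^0$ is
homotopy equivalent to the complement of the vanishing spheres in a smooth $X_b$, so it is
simply connected. Hence the class $w_2$ of our bundle descends to $H^2(X^0,\Z/2)$. Near a node
the bundle reduces to its $2\times2$ analogue, an $SO_2(\C)$-bundle with the simply connected
total space $(\C^2\setminus0)^2$. So $w_2$ is non-zero on each link $S^2\times S^3$. The exact
sequence
$$H^2(X^0,\Z/2)\to(\Z/2)^k\to H^3(X_b,\Z/2)$$
now proves the claim. Thus the primitive sublattice $\Lambda\subset H$ spanned rationally by
the $\delta_j$ is strictly larger than $\sum\Z\delta_j$.

\step{II} Suppose $Z$ is a smooth symplectic model. The Hamiltonians $a_j$ define an action of
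the compact torus $K=\Lambda_\R/\Lambda$ on $Z$, which is free on $J$. Its holomorphic moment
map is ${\bf a}:Z\to\Lambda^*\otimes\C$, with ${\bf a}(\delta_j)=a_j$. We show that $K$ has a
fixed point over $b_0$. For this we estimate the Liouville volume $V(\varepsilon)$ of the set
$\{|{\bf a}|\leq\varepsilon\}$ over a small neighborhood of $b_0$.

In our coordinates, the volume of a fiber of $J$ is a constant times
$|\det\partial\overline\partial h(s)|$. By the Picard-Lefschetz formula, $s$ differs from a
holomorphic vector-valued function by $\pm(2\pi i)^{-1}\sum a_j\log(a_j)\,\delta_j$. So $h(s)$
is the sum of a real analytic function and a non-zero multiple of $\sum|a_j|^2\log|a_j|$. The
locus ${\bf a}=0$ is the gauged Kuranishi space of a small resolution $X'$ of $X$ [Fr]. On it
$\partial\overline\partial h(s)$ is the form $h$ on $F^2H^3(X')$, which is non-degenerate. Hence
the determinant is comparable to $\prod|\log|a_j||$, and
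\begin{equation}V(\varepsilon)\geq C^{-1}\varepsilon^{2k}|\log\varepsilon|^k.\label{vol}\end{equation}

Let $z\in Z$ lie over $b_0$, and let $K'$ be the identity component of its stabilizer, of
dimension $r$. By the equivariant Darboux theorem, the moment map of $K'$ near $z$ is a constant
times $\sum x_jy_jw_j$. Here $x_j,y_j$ are the Darboux coordinates of non-zero weights
$\pm w_j$. The other $k-r$ components of ${\bf a}$ are $K'$-invariant and have independent
differentials at $z$. So together with the $x_j,y_j$ they form part of a coordinate system.

The action is effective, so we may assume that $w_1,\dots,w_r$ are independent. When all other
coordinates are fixed, the condition $|{\bf a}|\leq\varepsilon$ confines each $x_jy_j$, $j\leq r$,
to a disc of radius $O(\varepsilon)$. This confines $(x_j,y_j)$ to a set of volume
$O(\varepsilon^2|\log\varepsilon|)$. So a neighborhood of $z$ contributes
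$O(\varepsilon^{2k}|\log\varepsilon|^r)$ to $V(\varepsilon)$. By (\ref{vol}) and compactness, $r=k$
for some $z$.

\step{III} At such a fixed point, consider the subspace on which only $x_j,y_j$ with $j\leq k$
are non-zero. Its general point lies over $B^\circ$, and so has trivial stabilizer. Hence
$w_1,\dots,w_k$ is a basis of $\Lambda^*$. If we also set $x_j=y_j=0$ for one $j$, we get points
with non-trivial stabilizer, which must lie over $\{a_1\cdots a_k=0\}$. So each hyperplane
spanned by $k-1$ of these weights is one of the $\delta_j^\perp$. Since the $\delta_j$ are
primitive, the dual basis of $\Lambda$ consists of the $\pm\delta_j$. This contradicts Step I.
\QED

\noindent\underline{Remark}.\par\nobreak
For complete families, then, the class of canonical singularities in Theorem 1 cannot be
enlarged, and the symplectic singularities cannot be removed. We have not settled the case of
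non-normal bases. The normalization of a smoothing component of ${\rm Def}(X)$ might fail to be
an immersion along some divisors, as happens along a cuspidal edge. Theorem 1 applies to the
complement of these divisors in the normalization. We do not know whether such divisors occur.

\bigskip\bigskip
\centerline{\bf REFERENCES}
\begin{list}{}{\leftmargin=58pt\labelwidth=52pt\labelsep=6pt\itemsep=1pt
\renewcommand{\makelabel}[1]{[#1]\hfil}}
\item[Ad] N. Addington: {\it The derived category of the intersection of four quadrics},
arXiv:0904.1764.
\item[BD] R. Bielawski and A. Dancer: {\it The geometry and topology of toric hyperk\"ahler
manifolds}, Comm. Anal. Geom. {\bf 8} (2000).
\item[BS] C. B\u anic\u a and O. St\u an\u a\c sil\u a: {\it Algebraic methods in the global
theory of complex spaces}, Wiley (1976).
\item[Be] A. Beauville: {\it Symplectic singularities}, Invent. Math. {\bf 139} (2000).
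\item[Bo] A. Borel: {\it Some metric properties of arithmetic quotients of symmetric spaces and
an extension theorem}, J. Diff. Geometry {\bf 6} (1972).
\item[Cl] H. Clemens: {\it The N\'eron model for families of intermediate Jacobians acquiring
``algebraic'' singularities}, Publ. Math. IHES {\bf 58} (1983).
\item[dCKS] M. de Cataldo, Y.-J. Kim and C. Schnell: {\it Meromorphic group actions and the
support theorem for Lagrangian fibrations}, arXiv:2607.12312.
\item[DDDHP] D.-E. Diaconescu, R. Dijkgraaf, R. Donagi, C. Hofman and T. Pantev: {\it Geometric
transitions and integrable systems}, arXiv:hep-th/0506196.
\item[DM] R. Donagi and E. Markman: {\it Cubics, integrable systems, and Calabi-Yau threefolds},
arXiv:alg-geom/9408004.
\item[FC] G. Faltings and C.-L. Chai: {\it Degeneration of abelian varieties}, Springer (1990).
\item[Fr] R. Friedman: {\it Simultaneous resolution of threefold double points}, Math. Ann.
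{\bf 274} (1986).
\item[Fu] O. Fujino: {\it Minimal model program for projective morphisms between complex
analytic spaces}, arXiv:2201.11315.
\item[GGK] M. Green, P. Griffiths and M. Kerr: {\it N\'eron models and limits of Abel-Jacobi
mappings}, Compositio Math. {\bf 146} (2010).
\item[Gr1] M. Gross: {\it The deformation space of Calabi-Yau $n$-folds with canonical
singularities can be obstructed}, arXiv:alg-geom/9402014.
\item[Gr2] M. Gross: {\it Deforming Calabi-Yau threefolds}, Math. Ann. {\bf 308} (1997).
\item[Jo] T. J\'ozefiak: {\it Ideals generated by minors of a symmetric matrix}, Comment. Math.
Helv. {\bf 53} (1978).
\item[KKSS] S. Katz, A. Klemm, T. Schimannek and E. Sharpe: {\it Topological strings on
noncommutative resolutions}, arXiv:2212.08655.
\item[KM] J. Koll\'ar and S. Mori: {\it Birational geometry of algebraic varieties}, Cambridge
(1998).
\item[KSc] S. Kebekus and C. Schnell: {\it Extending holomorphic forms from the regular locus of
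a complex space to a resolution of singularities}, arXiv:1811.03644.
\item[KSo] M. Kontsevich and Y. Soibelman: {\it Wall-crossing structures in Donaldson-Thomas
invariants, integrable systems and mirror symmetry}, arXiv:1303.3253.
\item[Ka] D. Kaledin: {\it Symplectic singularities from the Poisson point of view}, J. Reine
Angew. Math. {\bf 600} (2006).
\item[Ko] S. Kov\'acs: {\it Rational, log canonical, Du Bois singularities: on the conjectures of
Koll\'ar and Steenbrink}, Compositio Math. {\bf 118} (1999).
\item[LLX] Y. Liu, Z. Liu and C. Xu: {\it Irreducible symplectic varieties with a large second
Betti number}, arXiv:2410.01566.
\item[LSV] R. Laza, G. Sacc\`a and C. Voisin: {\it A hyper-K\"ahler compactification of the
intermediate Jacobian fibration associated with a cubic 4-fold}, Acta Math. {\bf 218} (2017).
\item[Ma] D. Matsushita: {\it Equidimensionality of Lagrangian fibrations on holomorphic
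symplectic manifolds}, Math. Res. Lett. {\bf 7} (2000).
\item[Na] Y. Namikawa: {\it On deformations of Calabi-Yau 3-folds with terminal singularities},
Topology {\bf 33} (1994).
\item[Nk] N. Nakayama: {\it Zariski-decomposition and abundance}, MSJ Memoirs {\bf 14} (2004).
\item[Sac] G. Sacc\`a: {\it Compactifying Lagrangian fibrations}, arXiv:2411.06505.
\item[Sai] M. Saito: {\it Admissible normal functions}, J. Algebraic Geom. {\bf 5} (1996).
\item[Sc] W. Schmid: {\it Variation of Hodge structure: the singularities of the period mapping},
Invent. Math. {\bf 22} (1973).
\item[Sl] M. Schlessinger: {\it Rigidity of quotient singularities}, Invent. Math. {\bf 14} (1971).
\item[Sn] C. Schnell: {\it Complex analytic N\'eron models for arbitrary families of intermediate
Jacobians}, Invent. Math. {\bf 188} (2012).
\item[St1] J. Steenbrink: {\it Limits of Hodge structures}, Invent. Math. {\bf 31} (1976).
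\item[St2] J. Steenbrink: {\it Mixed Hodge structure on the vanishing cohomology}, in Real and
complex singularities (Oslo 1976), Sijthoff and Noordhoff (1977).
\item[vdD] L. van den Dries: {\it Tame topology and o-minimal structures}, Cambridge (1998).
\item[W] C.-L. Wang: {\it Quasi-Hodge metrics and canonical singularities}, arXiv:math/0211456.
\item[Z] S. Zucker: {\it Generalized intermediate Jacobians and the theorem on normal functions},
Invent. Math. {\bf 33} (1976).
\end{list}

\end{document}
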